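\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The threshold for nonuniqueness]{The threshold for nonuniqueness of weak solutions of the periodic cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

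\begin{abstract}
For the cubic nonlinear Schr\"odinger equation on the circle, every datum in $H^s$, $s<\frac16$, has infinitely many solutions in $C^0(H^s)$ which are smooth outside a compact set of times of Hausdorff dimension zero and satisfy Duhamel's formula with the pointwise nonlinearity. Uniqueness fails in the same way in every rearrangement-invariant space not contained in $L^3$. This is optimal: every distributional solution that is locally in space-time $L^3$ is one of Bourgain's $L^2$ solutions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$ and $\omega\in\R\setminus\{0\}$. We study the Cauchy problem
\begin{equation}\label{nls}
\left\{
\begin{aligned}
&iu_t+u_{xx}+\omega\N(u)=0\\
&u(0,x)=u_0(x)
\end{aligned}
\right.
\tag{NLS}
\end{equation}
for each of the two nonlinearities
\[
\N(u)=|u|^2u,\qquad \N(u)=\big(|u|^2-2\mu(|u|^2)\big)u,
\]
where $\mu$ denotes the mean over $\T$. The second gives the \emph{modified} equation. All our results hold for both.

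By Bourgain's work \cite{bourgain}, each $u_0\in L^2$ has exactly one solution in $C^0(\R,L^2)\cap L^4_{\rm loc}(\R\times\T)$, and its $L^2$ norm is constant. The solutions of the two equations differ by the factor $e^{2i\omega t\mu(|u_0|^2)}$. We call them \emph{Bourgain solutions}.

Christ \cite{christ} discovered that uniqueness fails in larger classes. For every $s<0$ he constructed a nonzero generalized solution of the modified equation in $C^0([0,1],H^s)$ with $u_0=0$. Peng \cite{peng} recently did this for the unmodified equation and every $s<\frac16$. At $s=\frac16$ uniqueness holds, by Guo, Kwon, and Oh \cite{gko}. In both constructions the nonlinear term has to be interpreted through a summation procedure in frequency space. The question remains whether uniqueness can fail when $\N(u)$ is the pointwise product, and above all whether it can fail for distributional solutions in the ordinary sense, those for which $|u|^3$ is locally integrable.

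We answer both parts of this question. Uniqueness fails, for every datum in $H^s$ with $s<\frac16$, among solutions that are classical on an open set of times of full measure and satisfy the usual integral equation. On the other hand, it never fails for ordinary distributional solutions, even if no bound or continuity in time is assumed. Together these results locate the threshold exactly in several scales of function spaces.

\section{Results}

\subsection{Definitions}
Write $L=i\partial_t+\partial_x^2$, $\widehat f(n)=\mu(fe^{-inx})$, and $\|f\|_{H^s}^2=\sum\langle n\rangle^{2s}|\widehat f(n)|^2$. Let $\Pi_N$ be the projection onto the frequencies $|n|\le N$. The norm of $F$ in $C^{-1}([0,1],H^s)$ is the norm of $\int_0^tF$ in $C^0([0,1],H^s)$.

\begin{definition}[\cite{christ}]
A sequence of \emph{cutoffs} is a sequence of Fourier multiplier operators $\cP_N$ whose multipliers $m_N$ are finitely supported, uniformly bounded, and tend pointwise to $1$. An element $u$ of $C^0([0,1],H^s)$ is a \emph{weak solution in the extended sense} if $\omega\N(\cP_Nu)\to-Lu$ in $\mathcal D'((0,1)\times\T)$ for every sequence of cutoffs.
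\end{definition}

\begin{definition}
An element $u$ of $C^0([0,1],H^s)$ is an \emph{almost classical solution} if it is $C^\infty$ on $([0,1]\setminus\Sigma)\times\T$ for some compact set $\Sigma$ of Hausdorff dimension zero, the pointwise defined function $\N(u)$ belongs to $L^1([0,1],H^{s-2})$, and
\begin{equation}\label{duhamel}
u(t)=e^{it\Delta}u(0)+i\omega\int_0^te^{i(t-t')\Delta}\N(u(t'))\,dt'\qquad(0\le t\le1).
\end{equation}
\end{definition}

\begin{definition}\label{def:subcubic}
A \emph{profile} is a function $P\in C^\infty(\T)$ with $P\ge0$, $\widehat P\ge0$ and $\mu(P^3)=1$. Let $X$ be a Banach space with continuous inclusions $C^\infty(\T)\subset X\subset H^s$, where $s\le1$. We call $X$ \emph{subcubic} if
\begin{enumerate}
\item $f\mapsto e^{inx}f(\sigma x)$ is bounded on $X$ for each $n\in\Z$ and each integer $\sigma\ge1$;
\item there are profiles of arbitrarily small norm in $X$.
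\end{enumerate}
The closure of $C^\infty(\T)$ in $X$ is denoted by $X_0$.
\end{definition}

We check in \S\ref{sec:spaces} that the following spaces are subcubic: $H^s$ for $s<\frac16$; the Besov space $B^{1/6}_{2,p}$ for $p>3$; the space $\mathcal H^p=\{f:\widehat f\in\ell^p\}$ for $p>\frac32$; and every rearrangement-invariant Banach function space on $\T$, in the sense of \cite{bs}, that is not contained in $L^3$.

\subsection{Nonuniqueness}

\begin{theorem}\label{thm:non}
Let $X\subset H^s$ be subcubic. For every $V\in C^0([0,1],X_0)$ and $\eps>0$ there is an almost classical solution $u\in C^0([0,1],X_0)$ such that
\[
u(0)=V(0),\qquad \|u-V\|_{C^0([0,1],X)}\le\eps.
\]
It is also a weak solution in the extended sense, and for every sequence of cutoffs, $e^{-it\Delta}\N(\cP_Nu)\to e^{-it\Delta}\N(u)$ in $C^{-1}([0,1],H^s)$.

If $X=H^s$ with $s<0$, and $1\le r<3$, then $u$ can be chosen to lie also in $L^r([0,1],L^\infty)$.
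\end{theorem}

In particular every datum in $X_0$ has infinitely many solutions.

\subsection{Uniqueness}

\begin{theorem}\label{thm:uni}
Let $I$ be an open interval. If $u\in L^3_{\rm loc}(I\times\T)$ satisfies $Lu+\omega\N(u)=0$ in the sense of distributions, then $u$ agrees almost everywhere with a Bourgain solution.
\end{theorem}

Thus Christ's theorem has no analogue for ordinary distributional solutions, for any $s$. Nor can such a solution attain a datum outside $L^2$, even as a limit in $\mathcal D'(\T)$.

\begin{corollary}\label{cor}
Let $1\le p,r\le\infty$. Weak solutions in the extended sense on $[0,1]$ are determined by their initial data
\begin{enumerate}
\item[(a)] in $C^0(X)$, for $X$ rearrangement-invariant, if and only if $X\subset L^3$;
\item[(b)] in $C^0(B^{1/6}_{2,p})$ if and only if $p\le3$;
\item[(c)] in $C^0(\mathcal H^p)$ if and only if $p\le\frac32$;
\item[(d)] in $C^0(H^s)\cap L^r(L^p)$, for $s<0$, if and only if $r\ge3$ and $p\ge3$.
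\end{enumerate}
\end{corollary}

\subsection{Earlier results}
Theorem~\ref{thm:non} contains the main theorem of \cite{christ}, and (c) widens the range $p>2$ of nonuniqueness found there. Peng's solution \cite{peng} has zero datum and lies in $C^0(H^s)\cap C^0(L^p)$ for all $s<\frac16$ and $p<3$. The choice $X=B^{1/6}_{2,4}$ already gives more regularity than this. His notion of solution is a different strengthening of Christ's: the trilinear Fourier series of the nonlinearity converges absolutely in a weighted $C^0_t$ norm. We do not claim that property for our solutions.

Uniqueness was known in $C^0(H^{1/6})$ \cite{gko} and in $C^0(\mathcal H^{3/2})$ \cite{ohwang}. The result closest to Theorem~\ref{thm:uni} is due to Herr and Sohinger \cite{hs}, who proved uniqueness of mass-conserving solutions in $L^\infty_tL^2_x\cap L^p_{t,x}$ for $p>3$. Theorem~\ref{thm:uni} reaches the scale-invariant endpoint $p=3$ and removes the other hypotheses.

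\subsection{Discussion}
The proof of Theorem~\ref{thm:non} follows Christ's plan of cancelling a driving force by interactions of much higher frequencies. The perturbation with two carrier waves is Peng's \cite{peng}, and concentrated profiles with nonnegative Fourier coefficients were used by Gismondi, Ma, Pathak, and Radu \cite{gmpr}. Before each cancellation we confine the force to short time intervals, by the gluing method of Cheskidov and Luo \cite{cl}. We separate the carriers by a congruence rather than by their size. This lets the profile be chosen last, which is what makes the endpoint spaces accessible.

Theorem~\ref{thm:uni} uses the Zakharov--Shabat system \cite{zs}. A regularization of an $L^3$ solution solves the equation up to a force that is small in $L^1$. Such a force has little effect on the spectral invariants, provided that the transfer matrices stay bounded. Our main new estimate, Proposition~\ref{prop:var}, supplies this bound: if $u\in L^3$ and $Lu\in L^1$, then the spatial primitive of $u$ has bounded $p$-variation for some $p<2$, locally uniformly in time. Conservation of mass follows. We finish with a Liouville argument of the kind used for the Borg--Marchenko theorem \cite{bennewitz}; see \cite{zhang} for such an argument applied to regular solutions of the defocusing NLS hierarchy.

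\section{Reformulation in terms of Fourier coefficients}

A \emph{symbol} is a function $c:\Z^3\to\C$ with $|c|\le1$. For smooth $f$ define
\[
\widehat{\N_c(f)}(n)=\sum_{j-k+l=n}c(j,k,l)\,\widehat f(j)\overline{\widehat f(k)}\widehat f(l).
\]
Then $\N=\N_{c_0}$, where $c_0=1$ or $c_0=1-\delta_{jk}-\delta_{kl}$. Since $H^1$ is an algebra whose norm depends only on $|\widehat f|$, we have, uniformly in $c$,
\begin{equation}\label{lip}
\|\N_c(f)-\N_c(g)\|_{H^1}\le C(\|f\|_{H^1}+\|g\|_{H^1})^2\|f-g\|_{H^1}.
\end{equation}
The \emph{force} of a smooth function $v$ is $\cR(v)=Lv+\omega\N(v)$.

Fix a subcubic space $X\subset H^s$ and an interval $J=[a,b]\subset[0,1]$. Solutions are measured in one of two spaces:
\begin{align*}
&\text{Case I:}&&Y=C^0(J,X);\\
&\text{Case II:}&&Y=C^0(J,H^s)\cap L^r(J,L^\infty),\quad\text{where } X=H^s,\ s<0,\ r<3.
\end{align*}
Forces are measured in the Banach space $E=E(J)$ with norm
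\[
\|F\|_E=\|F\|_{L^1(J,H^{s-2})}+\Big\|\int_a^te^{-it'\Delta}F(t')\,dt'\Big\|_{C^0(J,H^s)}.
\]
For smooth $F$ put $F^*(n)=\max_J|\widehat F(\cdot,n)|+\max_J|\partial_t\widehat F(\cdot,n)|$. We shall use the bounds
\begin{gather}
\|F\|_E\le2\|F\|_{L^1(J,H^s)},\qquad \|Lw\|_E\le C\|w\|_{C^1(J,H^s)},\label{E1}\\
\|F\|_E\le C\Big(\sum_n\langle n\rangle^{-2}F^*(n)^2\Big)^{1/2}.\label{E2}
\end{gather}
The bound for $Lw$ follows from $e^{-it\Delta}Lw=i\partial_t(e^{-it\Delta}w)$. For \eqref{E2}, integrate by parts to get $|\int_a^te^{in^2t'}\widehat F(t',n)\,dt'|\le C\langle n\rangle^{-2}F^*(n)$, and recall that $s\le1$.

\section{The main step}

\begin{proposition}\label{prop:step}
Let $S\subset J$ be a finite union of nondegenerate closed intervals. Let $v\in C^\infty(J\times\T)$ satisfy $\cR(v)=0$ for $t\notin S$, and let $0<\eta<1$. Then there are $v'\in C^\infty(J\times\T)$ and a finite union $S'\subset S$ of nondegenerate closed intervals $I_i$ with $\sum|I_i|^\eta\le\eta$, such that $v'=v$ for $t$ outside the interior of $S$ in $\R$, $\cR(v')=0$ for $t\notin S'$, and
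\begin{gather}
\|v'-v\|_Y\le\eta,\qquad\|\cR(v')\|_E\le\eta,\label{step1}\\
\sup_c\|\N_c(v')-\N_c(v)\|_E\le2|\omega|^{-1}\|\cR(v)\|_E+\eta.\label{step2}
\end{gather}
\end{proposition}

It suffices to prove \eqref{step1} and \eqref{step2} with $\eta$ replaced by a multiple of $\eta$ depending only on $\omega$.

\subsection{Concentration of the force}
Let $F=\cR(v)$. Divide $S$ into nonoverlapping intervals $[a_i,b_i]$ of length at most $\delta$. On each of them let $v+h$ be the smooth solution of the equation with $h(a_i)=0$. By the elementary local theory in the algebras $H^k$, $k\ge1$, these solutions exist for small $\delta$ and are bounded in each $H^k$, uniformly in $i$ and $\delta$. Hence $\|h_t\|_{H^k}\le C_k$ and $\|h\|_{H^k}\le C_k\delta$. The equation then gives $ih_t=-F+O(\delta)$ in $H^1$, so that
\begin{equation}\label{hbound}
\max_{[a_i,b_i]}\|h\|_{H^{s-2}}\le\int_{a_i}^{b_i}\big(\|F\|_{H^{s-2}}+C\delta\big)\,dt.
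\end{equation}

For $0<\tau<\frac12\min(b_i-a_i)$, let $S'$ be the union of the intervals $[a_i,a_i+\tau]$ and $[b_i-\tau,b_i]$. Choose $\chi\in C_c^\infty(\bigcup(a_i,b_i))$ equal to $1$ on $S\setminus S'$, monotone on each of these short intervals, and with $|\chi'|\le C/\tau$. Put $v_1=v+\chi h$. Its force is
\[
F_1=F+L(\chi h)+\omega\big(\N(v_1)-\N(v)\big).
\]
This formula shows that the second terms in the $E$ norms of $F_1$ and $F$ differ by $O(\delta)$. Moreover $F_1$ vanishes for $t\notin S'$, and on $S'$ it equals $i\chi'h+O(1)$ in $H^1$. As $\int_{a_i}^{b_i}|\chi'|=2$, \eqref{hbound} gives
\[
\|F_1\|_{L^1H^{s-2}}\le2\|F\|_{L^1H^{s-2}}+C\delta+C|S'|.
\]
Using also \eqref{lip}, we can therefore fix $\delta$ and the intervals $[a_i,b_i]$ so that, for all small $\tau$,
\begin{equation}\label{glue}
\|v_1-v\|_Y+\sup_c\|\N_c(v_1)-\N_c(v)\|_E\le\eta,\qquad\|F_1\|_E\le2\|F\|_E+\eta.
\end{equation}
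The condition $\sum|I_i|^\eta\le\eta$ also holds for small $\tau$. With constants independent of $\tau$,
\begin{equation}\label{tau}
|S'|\le C\tau,\qquad\|v_1\|_{C^0H^1}\le C,\qquad\|F_1\|_{C^0H^1}\le C/\tau.
\end{equation}

\subsection{Construction of $v'$}
Given $\tau$, use \eqref{E1} to choose an integer $K\ge1$ and a smooth function $\zeta(t)$, supported in the interior of $S'$ and with $0\le\zeta\le1$, such that
\[
G=\zeta^3\Pi_KF_1\quad\text{satisfies}\quad\|F_1-G\|_E\le\eta.
\]
Set $\alpha_1=\tau^{-1/3}\zeta$ and $\alpha_2=-\omega^{-1}\tau^{2/3}\zeta\,\overline{\Pi_KF_1}$, so that $\omega\alpha_1^2\overline{\alpha_2}=-G$. For an integer $\sigma>6K$ and a profile $P$, define
\[
w=P(4\sigma x)\big(\alpha_1e^{i\sigma x}+\alpha_2e^{2i\sigma x}\big),\qquad v'=v_1+w.
\]
The assertions about supports are then satisfied. Put $D=\sum_k(\alpha_1^*(k)+\alpha_2^*(k))$, which does not depend on $\sigma$ or $P$.

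\begin{lemma}\label{lem:cubic}
We have $\omega\Pi_{\sigma/2}\N(w)=-G$. For every symbol $c$,
\[
\|\Pi_{\sigma/2}\N_c(w)\|_E\le|\omega|^{-1}\|G\|_E,\qquad
\|(1-\Pi_{\sigma/2})\N_c(w)\|_E\le CD^3\sigma^{-1/2},
\]
with $C$ independent of $P$ and $\sigma$.
\end{lemma}

\begin{proof}
The function $w$ is the sum of the terms
\[
\widehat P(m)\,\widehat{\alpha_\nu}(t,k)\,e^{i(\sigma(\nu+4m)+k)x},\qquad\nu\in\{1,2\},\ m\in\Z,\ |k|\le K.
\]
Three such terms produce the frequency
\[
n=\sigma\big(\nu_1-\nu_2+\nu_3+4(m_1-m_2+m_3)\big)+k_1-k_2+k_3.
\]
Since $0\le\nu_1-\nu_2+\nu_3\le3$, we have $|n|\le\sigma/2$ exactly when $(\nu_1,\nu_2,\nu_3)=(1,2,1)$ and $m_1-m_2+m_3=0$. Also
\begin{equation}\label{Psum}
\sum_{m_1-m_2+m_3=m}\widehat P(m_1)\widehat P(m_2)\widehat P(m_3)=\widehat{P^3}(m)\le1,
\end{equation}
with equality for $m=0$, and all terms of this sum are nonnegative.

Because $\alpha_1$ is independent of $x$, it follows that the $n$-th coefficient of $\Pi_{\sigma/2}\N_c(w)$ is $-\omega^{-1}\gamma_n\widehat G(t,n)$, where $\gamma_n$ is an average of values of $c$ and is independent of $t$. Such a multiplier is a contraction on $E$. In the interactions concerned, the middle frequency differs from the other two, so $\gamma_n=1$ when $c=c_0$. Finally, \eqref{Psum} gives $\N_c(w)^*(n)\le D^3$ for all $n$, and \eqref{E2} yields the last assertion.
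\end{proof}

\subsection{Remainder terms}
Let $\cM_c=\N_c(v_1+w)-\N_c(v_1)-\N_c(w)$. We claim that the parameters can be chosen so that, for all $c$,
\begin{equation}\label{rem}
\|w\|_Y+\|Lw\|_E+\|\cM_c\|_E+\|(1-\Pi_{\sigma/2})\N_c(w)\|_E\le\eta.
\end{equation}

\emph{Case I.} Fix a small $\tau$, and then $K$ and $\zeta$. By Lemma~\ref{lem:cubic} we can fix $\sigma$ so that the last term is at most $\eta/2$ for every profile. Now let $\|P\|_X\to0$. Then $w\to0$ in $C^1(J,X)$ by Definition~\ref{def:subcubic}(1), which disposes of the first two terms. Also $\mu(P)\to0$, and $\mu(P^2)^2\le\mu(P)\mu(P^3)$, so $\|w^*\|_{\ell^2}\le D\|\widehat P\|_{\ell^2}\to0$. By Young's convolution inequality,
\[
\sup_n\cM_c^*(n)\le3\|v_1^*\|_{\ell^1}\|w^*\|_{\ell^2}\big(\|v_1^*\|_{\ell^2}+\|w^*\|_{\ell^2}\big)\to0,
\]
and \eqref{E2} applies.

\emph{Case II.} Take $P=1$. By \eqref{tau}, $\|\widehat w(t)\|_{\ell^1}\le C\tau^{-1/3}1_{S'}(t)$ and $\|\widehat{v_1}(t)\|_{\ell^1}\le C$. Since $s<0$, \eqref{E1} gives
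\[
\|\cM_c\|_E\le C\tau^{1/3},\qquad\|w\|_{L^rL^\infty}\le C\tau^{1/r-1/3},
\]
with $C$ independent of $\tau,K,\zeta,\sigma$. Fix a small $\tau$, then $K$ and $\zeta$, and let $\sigma\to\infty$. Then $w\to0$ in $C^1(J,H^s)$, and the last term of \eqref{rem} tends to zero. This proves the claim.

In both cases
\[
\cR(v')=(F_1-G)+Lw+\omega\cM_{c_0}+\omega(1-\Pi_{\sigma/2})\N(w),
\]
while $\N_c(v')-\N_c(v_1)=\N_c(w)+\cM_c$ and $\|G\|_E\le2\|F\|_E+2\eta$. Proposition~\ref{prop:step} now follows from \eqref{glue}, \eqref{rem} and Lemma~\ref{lem:cubic}. \qed

\section{A solution with prescribed initial datum}

\subsection{Solutions near a smooth function}

\begin{lemma}\label{lem:iter}
Let $v\in C^\infty(J\times\T)$ and $0<\eps<1$. There is $u\in Y$, with values in $X_0$ and smooth outside a compact set of times of dimension zero, such that $u=v$ at both endpoints of $J$, Duhamel's formula holds on $J$, and
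\[
\|u-v\|_Y\le\eps,\qquad\sup_c\|\N_c(u)-\N_c(v)\|_E\le C_\omega\big(\|\cR(v)\|_E+\eps\big).
\]
If symbols $c_N$ tend pointwise to $c$, then $\N_{c_N}(u)\to\N_c(u)$ in $E$.
\end{lemma}

\begin{proof}
Start from $v^{(0)}=v$ and $S_0=J$, and obtain $(v^{(k)},S_k)$ for $k\ge1$ by applying Proposition~\ref{prop:step} with $\eta=2^{-k}\eps$. The sequence $v^{(k)}$ converges in $Y$ to some $u$ with $\|u-v\|_Y\le\eps$, and the values at the endpoints never change. The compact set $\Sigma=\bigcap S_k$ has dimension zero. Since $u=v^{(k)}$ outside $S_k$, the function $u$ is smooth outside $\Sigma$.

By \eqref{step1} and \eqref{step2}, $\N_c(v^{(k)})$ converges in $E$, uniformly in $c$, and its limit obeys the stated bound. For each $t\notin\Sigma$ the sequence is eventually equal to $\N_c(u(t))$, so the limit is $\N_c(u)$. Duhamel's formula follows by letting $k\to\infty$ in
\[
e^{-it\Delta}v^{(k)}(t)-e^{-ia\Delta}v(a)=i\int_a^te^{-it'\Delta}\big(\omega\N(v^{(k)})-\cR(v^{(k)})\big)\,dt'.
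\]
For fixed $k$, dominated convergence gives $\N_{c_N}(v^{(k)})\to\N_c(v^{(k)})$ in $L^1(J,H^1)$. The uniformity in $c$ then proves the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:non}}
We may assume $\eps<1$. Let $u_0=V(0)$, and choose $f_j\in C^\infty(\T)$ with $\|f_j-u_0\|_X\le2^{-j}\eps$ for $j\ge1$. Choose $1>t_1>t_2>\dots>0$ so that $\|V(t)-u_0\|_X\le\eps$ for $t\le t_1$ and
\[
t_j\big(1+\|f_j\|_{H^3}+\|f_{j+1}\|_{H^3}\big)^3\le2^{-j}.
\]
On $J_j=[t_{j+1},t_j]$, $j\ge1$, let $v$ be affine in $t$, with $v(t_j)=f_j$ and $v(t_{j+1})=f_{j+1}$. On $J_0=[t_1,1]$ let $v$ be smooth, with $v(t_1)=f_1$ and $\|v-V\|_{C^0(J_0,X)}\le3\eps$. By \eqref{lip} and \eqref{E1},
\[
\|\cR(v)\|_{E(J_j)}+\sup_c\|\N_c(v)\|_{E(J_j)}+\|v\|^3_{L^3(J_j,L^\infty)}\le C2^{-j}.
\]

Apply Lemma~\ref{lem:iter} on each $J_j$ with $2^{-j}\eps$ in place of $\eps$, and set $u(0)=u_0$. The pieces join to give $u\in C^0([0,1],X_0)$ with $\|u-V\|_{C^0X}\le4\eps$, which suffices since $\eps$ is arbitrary. In Case II we also have $u\in L^rL^\infty$. The exceptional sets of the pieces, together with $0$ and the $t_j$, form a compact set of dimension zero.

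Extension by zero maps $E(J_j)$ isometrically into $E([0,1])$, and we have $\sup_c\|\N_c(u)\|_{E(J_j)}\le C2^{-j}$. Summing over $j$, we find that $\N_c(u)\in E([0,1])$, that \eqref{duhamel} holds, and that the last assertion of Lemma~\ref{lem:iter} holds on $[0,1]$.

Finally let $\cP_N$ be cutoffs with $|m_N|\le A$. For almost every $t$ we have $\N(\cP_Nu)=A^3\N_{c_N}(u)$, where
\[
c_N(j,k,l)=A^{-3}c_0(j,k,l)\,m_N(j)\overline{m_N(k)}m_N(l)\to A^{-3}c_0(j,k,l).
\]
Therefore $\N(\cP_Nu)\to\N(u)$ in $E([0,1])$. With \eqref{duhamel}, this gives the remaining assertions. \qed

\section{A linear estimate}

We turn to Theorem~\ref{thm:uni}. Call $q(t,x)$ \emph{regular} if it is a trigonometric polynomial in $x$, of fixed degree, whose coefficients are locally absolutely continuous in $t$.

\begin{proposition}\label{prop:var}
Let $0<d\le1$ and $p>\frac53$. Let $q$ be regular on $[-2d,2d]\times\T$, with $\|q\|_{L^3_{t,x}}+\|Lq\|_{L^1_{t,x}}\le1$ there. Then for every finite family of nonoverlapping intervals $I_j\subset[0,2\pi]$,
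\[
\sum_j\Big|\int_{I_j}q(0,x)\,dx\Big|^p\le C_{d,p}.
\]
\end{proposition}

Constants in this section may depend on $d$. The first step is to pair the forward Duhamel formula with the backward one.

\begin{lemma}\label{lem:pair}
There is a measurable $\Lambda:[0,d]\to[1,\infty]$ with $\int_0^dt^{-1/2}\Lambda(t)\,dt\le C$ such that for $0\le t\le d$ and $\psi\in H^{2/5}(\T)$,
\[
|\langle q(t),\psi\rangle|\le C\Lambda(t)^{1/2}\|\psi\|_{L^2}+C\|\psi\|_{H^{2/5}}.
\]
\end{lemma}

\begin{proof}
Put $g(t)=\|Lq(t)\|_{L^1}$ and
\[
\Lambda(t)=1+\iint_{-2d<t'<t<t''<2d}\frac{g(t')g(t'')}{(t''-t')^{1/2}}\,dt'\,dt''.
\]
The integral bound follows from Fubini's theorem and $\int_{t'}^{t''}|t|^{-1/2}dt\le C(t''-t')^{1/2}$.

Fix $t$ with $\Lambda(t)<\infty$, and an integer $N\ge1$. By the $L^3$ bound there are times $t_-<t<t_+$ within $d/N$ of $t$ such that $\|q(t_\pm)\|_{L^2}\le CN^{1/3}$. Let $f=\Pi_Nq(t)$ and $f_\pm=\Pi_Ne^{i(t-t_\pm)\Delta}q(t_\pm)$. Then
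\[
f-f_\pm=-i\int_{t_\pm}^t\Pi_Ne^{i(t-t')\Delta}Lq(t')\,dt'.
\]
Van der Corput's second derivative test \cite[Theorem 2.2]{gk} gives
\[
\Big|\sum_{|n|\le N}e^{i(nx-n^2h)}\Big|\le C\big(Nh^{1/2}+h^{-1/2}\big)\le Ch^{-1/2}\qquad(0<h\le2/N).
\]
Consequently
\[
|\langle f-f_-,f-f_+\rangle|\le\int_{t_-}^t\!\int_t^{t_+}\big|\langle\Pi_Ne^{i(t''-t')\Delta}Lq(t'),Lq(t'')\rangle\big|\,dt''dt'\le C\Lambda(t).
\]
Expanding the left side, we obtain
\[
\|\Pi_Nq(t)\|_{L^2}\le C\big(\Lambda(t)^{1/2}+N^{1/3}\big).
\]
Choose $N_0$ comparable to $\Lambda(t)^{3/2}$. The frequencies $|n|\le N_0$ contribute at most $C\Lambda(t)^{1/2}\|\psi\|_{L^2}$ to $\langle q(t),\psi\rangle$. For $N=2^kN_0$, the frequencies $N<|n|\le2N$ contribute at most $CN^{1/3-2/5}\|\psi\|_{H^{2/5}}$, and this is summable over $k\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:var}]
It is enough to show that for any $M$ nonoverlapping intervals $I_j=[a_j,b_j]$,
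\begin{equation}\label{weak}
\sum_{j=1}^M\Big|\int_{I_j}q(0,x)\,dx\Big|\le CM^{2/5}.
\end{equation}
Indeed, the $M$-th largest of the integrals in any family is then $O(M^{-3/5})$.

For $\ell=1,\frac12,\frac14,\dots$ let $M_\ell$ be the number of $j$ with $\pi\ell<|I_j|\le2\pi\ell$. Then $\sum M_\ell\le M$ and $M_\ell\le\min(M,2/\ell)$, whence
\begin{equation}\label{sums}
\sum_\ell M_\ell\ell^{1/2}\le CM^{1/2},\qquad\sum_\ell M_\ell^{1/2}\ell^\alpha\le C_\alpha M^{1/2-\alpha}\quad(0<\alpha<\tfrac12).
\end{equation}
Let $\phi_\ell=\sum\epsilon_j1_{I_j}$, summed over these $j$ and regarded as a function on $\R$. The unimodular constants $\epsilon_j$ are chosen so that the left side of \eqref{weak} is $\sum_\ell\langle q(0),\phi_\ell\rangle$. Since $\|\phi_\ell(\cdot+h)-\phi_\ell\|_{L^2}^2\le CM_\ell\min(|h|,\ell)$,
\begin{equation}\label{phinorm}
\|\phi_\ell\|_{L^2}\le CM_\ell^{1/2}\ell^{1/2},\qquad\|\phi_\ell\|_{H^{2/5}(\R)}\le CM_\ell^{1/2}\ell^{1/10}.
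\end{equation}

Put $K=M^{1/3}$ and $T_\ell=d\min(K^2\ell^2,\ell)$. The intervals $[T_\ell/2,T_\ell]$ do not overlap. By Lemma~\ref{lem:pair} they therefore contain times $t_\ell$ such that
\begin{equation}\label{times}
\sum_\ell T_\ell^{1/2}\Lambda(t_\ell)\le C.
\end{equation}
Let $\Phi_\ell(t)=k_t*\phi_\ell$ be the free evolution on $\R$, where $k_t(x)=(4\pi it)^{-1/2}e^{ix^2/4t}$. Fix a real $\chi\in C_c^\infty(\R)$ equal to $1$ on $[0,2\pi]$. With inner products taken on $\R$,
\[
i\frac d{dt}\langle\chi q,\Phi_\ell\rangle=\langle\chi Lq-\chi''q,\Phi_\ell\rangle-2\langle\chi'q,\partial_x\Phi_\ell\rangle.
\]
Integrate over $[0,t_\ell]$ and sum over $\ell$. This bounds the left side of \eqref{weak} by $C(A_1+A_2+A_3)$, where
\begin{gather*}
A_1=\sum_\ell|\langle\chi q(t_\ell),\Phi_\ell(t_\ell)\rangle|,\qquad
A_2=\sup_{t>0,\ x\in\R}\ \sum_{\ell:\,T_\ell\ge t}|\Phi_\ell(t,x)|,\\
A_3=\sum_\ell\|\partial_x\Phi_\ell\|_{L^{3/2}([0,T_\ell],\,L^2(\operatorname{supp}\chi))}.
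\end{gather*}

To estimate $A_1$, apply Lemma~\ref{lem:pair} to the periodization of $\chi\Phi_\ell(t_\ell)$, whose norms on $\T$ obey the bounds \eqref{phinorm}. By Cauchy--Schwarz, \eqref{times} and \eqref{sums},
\begin{align*}
A_1&\le C\Big(\sum_\ell M_\ell\,\ell\,T_\ell^{-1/2}\Big)^{1/2}+C\sum_\ell M_\ell^{1/2}\ell^{1/10}\\
&\le C\big(M/K+M^{1/2}\big)^{1/2}+CM^{2/5}\le CM^{2/5}.
\end{align*}

For $A_2$ we use the bound for Fresnel integrals,
\[
|k_t*1_{I_j}(x)|\le C\min\big(1,\sqrt t/\operatorname{dist}(x,I_j)\big).
\]
The intervals that occur when $T_\ell\ge t$ have length at least $\sqrt t/K$. The $k$-th of them on either side of $x$ is thus at distance at least $(k-1)\sqrt t/K$ from $x$. Hence $A_2\le CK\log(2M)\le CM^{2/5}$.

Lastly, $\partial_x\Phi_\ell=\sum\epsilon_j(k_t(x-a_j)-k_t(x-b_j))$, and
\[
\Big|\sum\epsilon_jk_t(x-a_j)\Big|=(4\pi t)^{-1/2}\Big|\sum\epsilon_je^{ia_j^2/4t}e^{-ixa_j/2t}\Big|.
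\]
For $t\le T_\ell\le\ell$ the frequencies $a_j/2t$ in this sum are $1$-separated. By almost orthogonality, its norm in $L^2(\operatorname{supp}\chi)$ is at most $Ct^{-1/2}M_\ell^{1/2}$. The same holds with $b_j$ in place of $a_j$. So $A_3\le C\sum M_\ell^{1/2}\ell^{1/6}\le CM^{1/3}$, and \eqref{weak} is proved.
\end{proof}

\section{Solutions with integrable nonlinearity}

Let $u$ be as in Theorem~\ref{thm:uni}. By the equation, each Fourier coefficient of $u$ has a locally absolutely continuous representative. We use these to define $u(t)$ for every $t\in I$. Multiplication by $\exp(2i\omega\int^t\mu(|u|^2))$ turns a solution of the modified equation into one of the unmodified equation. After multiplying by a constant, we may therefore assume that
\[
Lu=2\kappa|u|^2u,\qquad\kappa=\pm1.
\]

Let $q=q_N$ be the $N$-th Fej\'er mean of $u$ in $x$. It is regular, $q_N\to u$ in $L^3_{\rm loc}$, and $Lq_N\to Lu$ in $L^1_{\rm loc}$. Hence
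\begin{equation}\label{force}
f=f_N:=-i\big(Lq-2\kappa|q|^2q\big)\to0\quad\text{in }L^1_{\rm loc}(I\times\T).
\end{equation}
Also $q_N(t)\to u(t)$ in $L^2$ whenever $u(t)\in L^2$. We usually omit the index $N$. For fixed $N$, the quantities differentiated in $t$ below are absolutely continuous, and identities involving their derivatives hold almost everywhere.

\subsection{The linear system}
For $z\in\C$ let
\[
A=\begin{pmatrix}z&q\\ \kappa\bar q&-z\end{pmatrix},\qquad
B=i\begin{pmatrix}2z^2-\kappa|q|^2&2zq+q_x\\ \kappa(2z\bar q-\bar q_x)&-2z^2+\kappa|q|^2\end{pmatrix}.
\]
Direct computation gives
\begin{equation}\label{curv}
A_t-B_x+[A,B]=\cE:=\begin{pmatrix}0&f\\ \kappa\bar f&0\end{pmatrix}.
\end{equation}
At each time define the transfer matrix by $\partial_xT(x,y)=A(x)T(x,y)$ and $T(y,y)=\Id$. Then $\det T=1$, and \eqref{curv} with variation of constants yields
\begin{equation}\label{Tt}
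\partial_tT(x,0)=B(x)T(x,0)-T(x,0)B(0)+\int_0^xT(x,y)\cE(y)T(y,0)\,dy.
\end{equation}

\begin{lemma}\label{lem:T}
For fixed $z$ and compact $J\subset I$, the matrices $T(x,y)$ are bounded uniformly in $N$, $t\in J$ and $x,y\in[0,2\pi]$.
\end{lemma}

\begin{proof}
Let $p=\frac74$, and write $[\,\cdot\,]_{a,b}$ for the $p$-variation seminorm on $[a,b]$. By Proposition~\ref{prop:var}, the primitive $Z(x)=\int_0^xA$ satisfies $[Z]_{0,2\pi}\le C$, uniformly in $N$ and $t\in J$. Write $T=T(\cdot,y)$. Since $p<2$, Young's inequality for Stieltjes integrals \cite{young} states that
\[
\Big|\int_a^bZ'(x)\big(T(x)-T(a)\big)\,dx\Big|\le C_p[Z]_{a,b}[T]_{a,b}.
\]
Thus $|T(b)-T(a)|\le[Z]_{a,b}(|T(a)|+C_p[T]_{a,b})$. Summing $p$-th powers over partitions of $[y,x]$ gives
\[
[T]_{y,x}\le[Z]_{y,x}\big(1+(1+C_p)[T]_{y,x}\big).
\]
As $[T]_{y,x}$ is finite, there is an absolute constant $\eta>0$ such that $[Z]_{y,x}\le\eta$ implies $|T(x,y)|\le2$. The interval $[0,2\pi]$ can be divided into at most $1+(C/\eta)^p$ intervals on which $[Z]\le\eta$. Multiplying the corresponding matrices proves the bound for $y\le x$, and $\det T=1$ gives the other case.
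\end{proof}

\begin{lemma}\label{lem:ric}
For each $R$ there is $z_0\ge1$ such that if $\|q\|_{L^2(\T)}\le R$ and $|\re z|\ge z_0$, then
\begin{equation}\label{ric}
\rho_x=\kappa\bar q-2z\rho-q\rho^2
\end{equation}
has a unique periodic solution $\rho=\rho[q]$ with $\|\rho\|_\infty\le1$. It depends smoothly on $q\in L^2$, and $\|\rho\|_\infty\le C_R|\re z|^{-1/2}\le\frac12$. Moreover, as $z\to+\infty$ through real values,
\begin{equation}\label{trace}
z\big(e^{-2\pi z}\tr T(2\pi,0)-1\big)\to\pi\kappa\,\mu(|q|^2).
\end{equation}
\end{lemma}

\begin{proof}
On $\T$, the operator $(2z+\partial_x)^{-1}$ is convolution with $e^{-2zx}/(1-e^{-4\pi z})$, $0<x<2\pi$. So for $|\re z|\ge1$,
\begin{equation}\label{res}
\|(2z+\partial_x)^{-1}\|_{L^2\to L^\infty}\le C|\re z|^{-1/2},\qquad\|(2z+\partial_x)^{-1}\|_{L^1\to L^\infty}\le C.
\end{equation}
The contraction principle and the implicit function theorem, applied to the equation $\rho=(2z+\partial_x)^{-1}(\kappa\bar q-q\rho^2)$ in $C^0(\T)$, give the assertions about $\rho$.

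The vector $\exp(\int_0^x(z+q\rho))\binom1\rho$ solves $\psi_x=A\psi$. Therefore
\[
\tr T(2\pi,0)=2\cosh\big(2\pi(z+\mu(q\rho))\big).
\]
As $z\to+\infty$, the operators $2z(2z+\partial_x)^{-1}$ are contractions on $L^2$ tending strongly to the identity, and $\|q\rho^2\|_{L^2}\to0$. Hence $2z\rho\to\kappa\bar q$ in $L^2$, which proves \eqref{trace}.
\end{proof}

\subsection{Conservation of mass}
Take the trace of \eqref{Tt} at $x=2\pi$. The first two terms on the right cancel, because $B$ is periodic. By Lemma~\ref{lem:T},
\[
|\partial_t\tr T(2\pi,0)|\le C_{z,J}\|f(t)\|_{L^1}\qquad(t\in J).
\]
Transfer matrices depend continuously on the potential in $L^1$. So \eqref{force} shows that, for each $z$, the trace associated with $u(t)$ is the same at all times at which $u(t)\in L^2$. By \eqref{trace}, the same is true of $\|u(t)\|_{L^2}$. These times have full measure, and the Fourier coefficients of $u$ are continuous, so Fatou's lemma gives $u(t)\in L^2$ for every $t\in I$. Thus
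\begin{equation}\label{mass}
\|u(t)\|_{L^2}\ \text{is finite and constant on }I.
\end{equation}

\subsection{Evolution of the Floquet solution}
Translate time so that $0\in I$. Fix $t_1\in I$, and let $J$ be the interval with endpoints $0$ and $t_1$. By \eqref{mass}, $\|q(t)\|_{L^2}\le R:=\|u(0)\|_{L^2}$. From now on, constants $C$ and implied constants in $O(\cdot)$ are independent of $N$, $z$ and $t\in J$.

Define $U_N(t,z)$ by $\partial_tU_N=B|_{x=0}\,U_N$ and $U_N(0,z)=\Id$. It is entire in $z$ and has determinant $1$.

\begin{lemma}\label{lem:U}
$|U_N(t,z)|\le Ce^{C|z|^2}$ for $t\in J$.
\end{lemma}

\begin{proof}
Let $\delta=c/(1+|z|)$, with $c=c(R)$ so small that $|T(x,y)-\Id|\le\frac12$ for $x,y\in[0,\delta]$. Choose $\phi\in C_c^\infty((0,\delta))$ with $\int\phi=1$, $0\le\phi\le C/\delta$ and $|\phi'|\le C/\delta^2$. Put $\Psi=T(x,0)U_N$ and $W=\int\phi\Psi\,dx$. Then $|W-U_N|\le\frac12|U_N|$, and by \eqref{Tt},
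\[
W_t=\int\phi B\Psi\,dx+O\big(\|f(t)\|_{L^1}|U_N|\big).
\]
Integrate by parts in the terms containing $q_x$ and $\bar q_x$, and use $\Psi_x=A\Psi$. The integral is then at most
\[
C|U_N|\int\big(\phi\,(|z|^2+|q|^2)+|\phi'||q|\big)\,dx\le C(1+|z|)^2|U_N|.
\]
Gronwall's inequality and \eqref{force} complete the proof.
\end{proof}

By Montel's theorem, a subsequence of $U_N(t_1,\cdot)$ converges locally uniformly to an entire function $U$, with $\det U=1$ and $|U(z)|\le Ce^{C|z|^2}$. The matrix $Q=\left(\begin{smallmatrix}0&1\\ \kappa&0\end{smallmatrix}\right)$ satisfies $B(z)=Q\overline{B(-\bar z)}Q^{-1}$, where the bar acts entrywise. Hence
\begin{equation}\label{sym}
U(z)=Q\,\overline{U(-\bar z)}\,Q^{-1}.
\end{equation}

\begin{lemma}\label{lem:floquet}
Let $y(t,z)=\binom1{\rho[u(t)](0)}$. If $z_0=z_0(R)$ is large enough, then for $|\re z|\ge z_0$,
\[
U(z)\,y(0,z)=\exp\big(t_1\Omega(z)+O(|\re z|^{-1/2})\big)\,y(t_1,z),
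\]
where the scalar $\Omega(z)$ depends only on $z$ and $u(0)$.
\end{lemma}

\begin{proof}
Fix $z$, and let $\rho=\rho[q(t)]$ and $\Gamma=\left(\begin{smallmatrix}1&0\\ \rho&1\end{smallmatrix}\right)$. By \eqref{ric},
\[
\Gamma^{-1}(A\Gamma-\Gamma_x)=\begin{pmatrix}z+q\rho&q\\0&-z-q\rho\end{pmatrix},\qquad
\Gamma^{-1}(B\Gamma-\Gamma_t)=\begin{pmatrix}\beta&B_{12}\\ \xi&-\beta\end{pmatrix}.
\]
Here $\beta=B_{11}+B_{12}\rho$, and the second identity defines the periodic function $\xi$. These two matrices satisfy \eqref{curv} with $\Gamma^{-1}\cE\Gamma$ on the right. The first column of that equation reads
\[
(q\rho)_t-\beta_x+q\xi=f\rho,\qquad\xi_x+2(z+q\rho)\xi=f\rho^2-\kappa\bar f.
\]
For large $z_0$, the second equation and \eqref{res} give $\|\xi\|_\infty\le\frac12\|\xi\|_\infty+C\|f\|_{L^1}$. So for almost every $t\in J$,
\begin{equation}\label{defect}
\|\xi\|_{L^\infty}+\|(q\rho)_t-\beta_x\|_{L^1}\le C\|f\|_{L^1}.
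\end{equation}

We next compute $\theta_N(t)=\int_0^t\beta(t',0)\,dt'$. Taking means over $[0,2\pi]$, integrating by parts, and using \eqref{ric}, we get
\[
\beta|_{x=0}=\mu(\beta)+\mu\big((x-\pi)\beta_x\big),\qquad
\mu(\beta)=i\mu\big(2z^2-2\kappa|q|^2+4zq\rho+q^2\rho^2\big).
\]
Let $o(1)$ denote quantities that tend to zero as $N\to\infty$, uniformly on $J$, for the fixed $z$. By \eqref{defect} and \eqref{force}, $\mu(q\rho)$ differs from its value at $t=0$ by $o(1)$. By \eqref{mass}, $\mu(|q(t)|^2)\to\mu(|u(0)|^2)$ pointwise and boundedly. Replacing $\beta_x$ by $(q\rho)_t$ with the help of \eqref{defect}, we obtain
\[
\theta_N(t)=t\,\Omega(z)+i\int_0^t\mu(q^2\rho^2)\,dt'+\Big[\mu\big((x-\pi)q\rho\big)\Big]_0^t+o(1),
\]
where
\[
\Omega(z)=i\mu\big(2z^2-2\kappa|u(0)|^2+4z\,u(0)\rho[u(0)]\big).
\]
The two middle terms are $O(|\re z|^{-1/2})$ by Lemma~\ref{lem:ric}. In particular, for fixed $z$ the functions $\theta_N$ are uniformly bounded on $J$.

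Let $y_N(t)$ be the first column of $\Gamma$ at $x=0$. The definitions of $\beta$ and $\xi$ give $By_N-\partial_ty_N=\beta y_N+\binom0\xi$ there. Hence
\[
\partial_t\big(e^{\theta_N}U_N^{-1}y_N\big)=-e^{\theta_N}U_N^{-1}\binom0{\xi(t,0)}.
\]
The right side tends to zero in $L^1(J)$, by Lemma~\ref{lem:U} and \eqref{defect}. So $U_N(t_1)y_N(0)=e^{\theta_N(t_1)}y_N(t_1)+o(1)$. Since $y_N(t)\to y(t,z)$, the lemma follows on passing to a further subsequence along which $\theta_N(t_1)$ converges.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uni}}
Let $\tilde u$ be the Bourgain solution with $\tilde u(0)=u(0)$. It satisfies the same hypotheses as $u$, and so gives rise to $\tilde U$ and $\tilde y$, with the same $\Omega$ and with $\tilde y(0,z)=y(0,z)$. The function $H=\tilde UU^{-1}$ is entire, and $|H(z)|\le Ce^{C|z|^2}$. By Lemma~\ref{lem:floquet},
\begin{equation}\label{H}
H(z)\,y(t_1,z)=\exp\big(O(|\re z|^{-1/2})\big)\,\tilde y(t_1,z)\qquad(|\re z|\ge z_0).
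\end{equation}
By \eqref{sym}, the same relation holds between $Q\overline{y(t_1,-\bar z)}$ and $Q\overline{\tilde y(t_1,-\bar z)}$. The vectors of the first pair are within $O(|\re z|^{-1/2})$ of $\binom10$, and those of the second pair are as close to $\binom0\kappa$. Therefore
\[
H(z)=\Id+O(|\re z|^{-1/2})\qquad(|\re z|\ge z_0).
\]
By the Phragm\'en--Lindel\"of principle, $H$ is also bounded in the strip $|\re z|\le z_0$. Liouville's theorem gives $H\equiv\Id$.

Now \eqref{H} says that $\rho[u(t_1)]$ and $\rho[\tilde u(t_1)]$ agree at $x=0$. Applying this to the spatial translates of $u$ and $\tilde u$, we see that they agree everywhere. Take $z=z_0$ and call the common function $\rho$. Subtracting the two equations \eqref{ric} gives
\[
|u(t_1)-\tilde u(t_1)|=|\rho|^2\,|u(t_1)-\tilde u(t_1)|
\]
almost everywhere. Since $|\rho|\le\frac12$ and $t_1$ was arbitrary, $u=\tilde u$. \qed

\section{Particular function spaces}\label{sec:spaces}

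\subsection{Subcubic spaces}
Each space listed after Definition~\ref{def:subcubic} lies between $C^\infty$ and some $H^s$, and plainly satisfies condition (1). To verify (2), fix an even function $\varphi\in C_c^\infty((-1,1))$, nonincreasing on $[0,1]$, with $\varphi(0)=1$ and nonnegative Fourier transform. A multiple of the convolution square of a narrow symmetric decreasing bump has these properties. Regard $\varphi_k(x)=\varphi(2^kx)$, $|x|\le\pi$, as a function on $\T$. Any nonzero finite combination of the $\varphi_k$ with nonnegative coefficients is a multiple of a profile. So it suffices to find such combinations $g_K$ with $\|g_K\|_X/\|g_K\|_{L^3}\to0$.

First let $g_K=\sum_{k=1}^K2^{k/3}\varphi_k$. Then $\|g_K\|_{L^3}\ge cK^{1/3}$. The bound $\widehat{\varphi_k}(n)\le C2^{-k}(1+2^{-k}|n|)^{-2}$ gives
\[
0\le\widehat{g_K}(n)\le C\langle n\rangle^{-2/3}(1+2^{-K}|n|)^{-4/3}.
\]
Thus $g_K$ is bounded in $H^s$ for $s<\frac16$ and in $\mathcal H^p$ for $p>\frac32$. Its norm in $B^{1/6}_{2,p}$ is $O(K^{1/p})$, which suffices for $p>3$.

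Next let $X$ be rearrangement-invariant, and let $f\in X\setminus L^3$. We may assume that $f$ is nonnegative, even, and nonincreasing on $(0,\pi]$. Put
\[
g_K=\sum_{k=1}^K\big(f(2^{-k})-f(2^{1-k})\big)\varphi_k.
\]
Only indices with $2^{-k}>|x|$ contribute at $x$, so $0\le g_K\le f$ and $\|g_K\|_X\le\|f\|_X$. Choose $\theta>0$ with $\varphi(\theta)\ge\frac12$. For small $x\ne0$, the increasing limit of $g_K(x)$ is at least $\frac12(f(2x/\theta)-f(1))$. By monotone convergence, $\|g_K\|_{L^3}\to\infty$.

\subsection{Proof of Corollary~\ref{cor}}
The failure of uniqueness in (a), (b) and (c) now follows from Theorem~\ref{thm:non}. In (d), use the last assertion of that theorem if $r<3$. If $p<3$, use the theorem with $X=L^{\max(p,2)}$.

In all the remaining cases the class is contained in $L^3([0,1]\times\T)$. For (c) this is the Hausdorff--Young inequality. For (b) it follows by real interpolation:
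\[
B^{1/6}_{2,3}=(L^2,H^{1/3})_{1/2,3}\subset(L^2,L^6)_{1/2,3}=L^3.
\]
The Fej\'er means form a sequence of cutoffs, so a weak solution in the extended sense that lies in $L^3([0,1]\times\T)$ is a distributional solution. By Theorem~\ref{thm:uni} and continuity at $t=0$, it is the Bourgain solution with the same datum. \qed

\end{document}
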